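\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Liouville structures on toric resolutions]{A positivity criterion for Liouville structures on resolutions of toric threefold singularities}
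\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The link of an isolated toric singularity of complex dimension three is a contact five-manifold. The basic examples are the \textbf{lens spaces}, which have no Weinstein fillings and many of which are known to have no Liouville fillings either. We determine exactly which projective toric resolutions of such a singularity can be deformed to a \textbf{Liouville filling} of the link: this is possible if and only if the canonical class is positive on every compact curve.

In particular, a five-dimensional lens space, or any contact toric five-manifold of Reeb type, is Liouville fillable whenever the \textbf{canonical model} of its singularity is smooth. This condition can be read off from a lattice polyhedron, and it allows exceptional sets with arbitrarily many components. The construction uses the foliation defined by a holomorphic two-form. Its compact leaves, which cannot be avoided when exceptional surfaces meet, are removed by a second-order deformation governed by their twisted cohomology.
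\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be an isolated toric singularity of complex dimension three and let $Y\to X$ be a projective toric resolution. We prove that
\begin{enumerate}
\item if the canonical class $K_Y$ is positive on every compact curve, then the K\"ahler form on a neighbourhood of the exceptional set can be deformed to a Liouville structure filling the link of $X$, and
\item if it is not, then no such deformation exists.
\end{enumerate}
The positivity in question is a property of the lattice, so we also get
\begin{enumerate}
\item[(3)] an explicit arithmetic condition under which a five-dimensional lens space with arbitrary weights is Liouville fillable.
\end{enumerate}

The problem comes from the study of quotient singularities. The link of an isolated singularity carries a natural contact structure, and algebraic geometry offers two ways to fill it. A smoothing gives a Stein filling, while a resolution gives a K\"ahler filling which contains compact curves and so is not exact. For an isolated quotient singularity $\C^n/G$ with $n\ge3$ there is no smoothing, by Schlessinger's rigidity theorem \cite{Sc}. There is not even a Weinstein filling, for topological reasons (see \cite{EKP} and Remark~\ref{rem:weinstein}). Whether the link can have a Liouville, or exact, filling is more delicate. Eliashberg conjectured that the standard $\R\mathrm{P}^{2n-1}$ has none for $n\ge3$. After partial results of Zhou \cite{Z1} and of Ghiggini and Niederkr\"uger \cite{GN}, this was proved by Zhou \cite{Z2}, who also excluded Liouville fillings for many other terminal quotient singularities, including all those of dimension three. These results are all obstructions. We know of no published example of a Liouville fillable link of an isolated quotient singularity with $n\ge3$.

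Toric singularities are a natural setting for the existence question. They include the cyclic quotients, and their links are the contact toric manifolds of Reeb type \cite{BG,Le}, whose strong fillability was studied by Marinkovi\'c \cite{Ma}. Suppose $X$ is given by a cone $\tau$ and a lattice $N$, and let $\Delta_\tau$ be the convex hull of the nonzero lattice points of $\tau$. The fan over the bounded faces of $\Delta_\tau$ defines the \textbf{canonical model} of $X$. Our main result, Theorem~\ref{thm:main}, says that a projective toric resolution deforms to a Liouville domain precisely when it is the canonical model. Thus the link is Liouville fillable whenever
\begin{equation}\label{eq:criterion}
\text{every bounded facet of $\Delta_\tau$ is a triangle whose vertices form a basis of $N$.}
\end{equation}
For instance, \eqref{eq:criterion} holds for
\begin{itemize}
\item the lens space of type $\frac1r(1,1,a)$, when the Hirzebruch--Jung continued fraction $r/a=[b_1,\dots,b_s]$ has all $b_i\ge3$ and $b_s\ge4$,
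\item the lens space of type $\frac1{p^3-1}(1,p,p^2)$, when $p\ge3$, and
\item the prequantization bundle of an ample line bundle $\mathcal L$ on a smooth toric surface $S$, when $K_S\otimes\mathcal L$ is ample.
\end{itemize}
In these three families the exceptional set is, respectively, a chain of $s$ surfaces, three surfaces with a common point, and a single surface.

We now outline the construction. By Sullivan's duality \cite{Su}, it is enough to find an almost complex structure with no closed positive current. We perturb the complex structure twice. The first perturbation is by an exact holomorphic two-form $\sigma$. It forces closed currents to lie in the exceptional set and to be tangent to the foliation $\ker\sigma$. For generic $\sigma$, holonomy then confines them to the torus-invariant curves. These curves survive the first perturbation, and a curve along which two exceptional surfaces meet would survive it for every choice of $\sigma$. The main point of the paper is to remove them. On an invariant curve $C$ the form $\sigma$ has $K_Y\cdot C+2$ zeros. The first cohomology of the complementary leaf, with coefficients in a rank one summand of the linear holonomy, therefore has dimension $K_Y\cdot C$. When this number is positive, the cup product gives a deformation of size $\delta$ which gains area of order $\delta^2$ along $C$. We show that all competing errors are $o(\delta^2)$.

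Several of these ideas have precedents. Hyperbolic dynamics underlies the non-Weinstein Liouville domains of McDuff, Geiges, Mitsumatsu, and Massot--Niederkr\"uger--Wendl \cite{Mc,Ge,Mi,MNW}. Creating positivity from holonomy and carrying it along leaves is an idea of Eliashberg and Thurston \cite{ET}. Proposition~\ref{prop:generic} and Proposition~\ref{prop:surface} are toric analogues of the theorems of Jouanolou \cite{Jo} and Brunella \cite{Br} on invariant curves and invariant measures of generic plane foliations. The obstruction in (2) follows the use of extremal rays by Ruan \cite{Ru} and Wilson \cite{Wi}.

Our classification concerns resolutions, and not all possible fillings. It leaves the following questions open.
\begin{itemize}
\item Which toric links are Liouville fillable when the canonical model is singular?
\item Does the criterion of Theorem~\ref{thm:main} hold for threefolds that are not toric?
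\item What is the exact criterion in higher dimensions, where spheres of negative Chern number can have nonzero Gromov--Witten invariants?
\end{itemize}

\bigskip

\noindent{\bf Notation and conventions.}

\medskip

$N\cong\Z^3$ is a lattice and $M$ is its dual. The character attached to $u\in M$ is $x^u$. An element $v\in N\otimes\C$ is identified with the holomorphic vector field it generates.

$\nu$ is the invariant three-form $d\log x_1\wedge d\log x_2\wedge d\log x_3$ on the torus.

$J_0$ is the integrable complex structure, and $d^cf=-df\circ J_0$.

A two-form $\omega$ \textbf{tames} $J$ if $\omega(v,Jv)>0$ for all $v\neq0$. A closed taming form is symplectic.

$f^+$ and $f^-$ are the positive and negative parts of a function $f$.

$F\lesssim G$ means that $F$ is at most a constant times $G$. The constant may depend on previously fixed forms and compact sets, but never on the parameter $\delta$ of Section~\ref{sec:construction}.

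\section{Toric singularities, links, and resolutions}\label{sec:toric}

This section fixes the spaces we work with and recalls the toric geometry we need. Our reference for the latter is \cite{CLS}.

\subsection{Links and Liouville resolutions}

Let $\tau\subset N\otimes\R$ be a three-dimensional strictly convex rational cone which is not regular, but whose proper faces are regular. The affine toric variety $X$ of $\tau$ is singular exactly at its fixed point $o$. Embed $X$ in some $\C^m$ by nonconstant monomials. By a \textbf{toric resolution} we mean a proper birational toric morphism $\pi\colon Y\to X$, with $Y$ smooth, which is an isomorphism over $X\setminus\{o\}$. Put
\[
E=\pi^{-1}(o),\qquad \rho=|\pi|^2,\qquad W=\{\rho\le1\}.
\]
The function $\rho$ is plurisubharmonic. Off $E$ it is strictly plurisubharmonic and has no critical points, since it increases along the flow of a suitable real one-parameter subgroup. The \textbf{link} of $X$ is $\partial W$ with the contact form $d^c\rho$. If $X=\C^3/G$, then interpolating linearly between $\rho$ and $|z|^2$ and applying Gray's theorem identifies the link with the standard contact lens space $S^5/G$.

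\begin{definition}\label{def:liouville}
A projective toric resolution $Y$ is \textbf{Liouville} if there is a path of symplectic forms on $W$, each taming $J_0$ along $\partial W$, which starts at a K\"ahler form and ends at an exact form $d\lambda$ with $\lambda=d^c\rho$ near $\partial W$.
\end{definition}

In this case $(W,\lambda)$ is a Liouville filling of the link.

\subsection{Compact orbits and the canonical class}

Throughout, $C$ denotes a compact torus-invariant irreducible curve in $Y$, and $S$ a compact torus-invariant irreducible surface. Let $\Gamma$ be the union of the curves $C$, and let $\partial S=S\cap\Gamma$. Then $E$ is the disjoint union of $\Gamma$ and the orbits $S\setminus\partial S\cong(\C^*)^2$.

A curve $C$ corresponds to a wall $\langle n_1,n_2\rangle$ between two cones $\langle n_1,n_2,n_3\rangle$ and $\langle n_1,n_2,n_4\rangle$. We write $d_C=K_Y\cdot C$. It is computed by
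\begin{equation}\label{eq:wall}
n_3+n_4=k_1n_1+k_2n_2,\qquad d_C=k_1+k_2-2 .
\end{equation}
Let $P\subset M\otimes\R$ be the polyhedron defined by $\langle u,n\rangle\ge1$ for all ray generators $n$ of the fan. The form $x^u\nu$ is holomorphic on $Y$ exactly when $u\in P$. For such $u$ the character $x^u$ is a regular function on $X$.

\begin{fact}\label{fact:ample}
Suppose $d_C>0$ for all $C$. Then $K_Y$ is ample and the fan of $Y$ is the normal fan of $P$. Each $C$ corresponds to a bounded edge of $P$ of lattice length $d_C$. Each $S$ corresponds to a bounded facet. The sections $x^u\nu$ with $u$ in this facet restrict to a basis of $H^0(S,K_Y|_S)$, and the others vanish on $S$.
\end{fact}

\begin{fact}\label{fact:klein}
We have $d_C>0$ for all $C$ if and only if the fan of $Y$ is the fan over the bounded faces of $\Delta_\tau$.
\end{fact}

Indeed, let $\varphi$ be the function on $\tau$ which is linear on each cone and equals $1$ on the ray generators. By \eqref{eq:wall}, positivity of all $d_C$ means that $\varphi$ is strictly concave with respect to the fan. As $Y$ is smooth, $\varphi\ge1$ on the nonzero lattice points of $\tau$. Hence $\{\varphi\ge1\}=\Delta_\tau$ when $\varphi$ is concave, and both conditions say that the triangles making up $\{\varphi=1\}$ are the bounded facets of $\Delta_\tau$.

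\emph{In Sections~\ref{sec:foliation}--\ref{sec:construction} we assume that $d_C>0$ for all $C$, and we fix a K\"ahler metric on $Y$.}

\section{An exact holomorphic two-form and its foliation}\label{sec:foliation}

Here we construct the two-form $\sigma$ and show that, for a generic choice, the only compact curves tangent to its kernel are the curves $C$.

\subsection{The two-form along an invariant curve}

Let $U$ be the set of lattice points on the bounded faces of $P$. Let $\mathcal V$ be the vector space of tuples $(v_u)_{u\in U}$ with $v_u\in N\otimes\C$ and $\langle u,v_u\rangle=0$. To such a tuple we attach the holomorphic two-form
\[
\sigma=\sum_{u\in U}\iota_{v_u}(x^u\nu).
\]
Each summand is closed, because its differential is $\langle u,v_u\rangle x^u\nu$. It is an eigenvector of eigenvalue $1$ for the Lie derivative along any $v'$ with $\langle u,v'\rangle=1$, so by Cartan's formula it is exact. Thus $\sigma$ is exact.

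On the set $Y^\circ=\{\sigma\neq0\}$ the kernel of $\sigma$ is a holomorphic foliation by curves, which we call $\F$. We put
\[
W^\circ=W\cap Y^\circ,\qquad C^\circ=C\cap Y^\circ,\qquad S^\circ=(S\setminus\partial S)\cap Y^\circ .
\]

Fix $C$, and let $(w_1,w_2,t)$ be the toric coordinates dual to $n_1,n_2,n_3$, so that $C$ is the closure of the $t$-axis. In this chart $\sigma=\iota_Z(dw_1\wedge dw_2\wedge dt)$, where
\begin{equation}\label{eq:Z}
Z=a_1w_1\partial_{w_1}+a_2w_2\partial_{w_2}+a_3t\,\partial_t
\end{equation}
and the $a_i$ are polynomials. In particular $Z$ is tangent to every torus orbit. Let $\alpha_i(t)=a_i(0,0,t)$. Only the points $u=(1,1,1+j)$ with $0\le j\le d_C$ contribute to the $\alpha_i$, and for these the conditions $\langle u,v_u\rangle=0$ amount to
\begin{equation}\label{eq:div}
\alpha_1+\alpha_2+(t\alpha_3)'=0 .
\end{equation}
So as the tuple ranges over $\mathcal V$, the pair $(\alpha_1,\alpha_3)$ ranges over all pairs of polynomials of degree at most $d_C$. Define the meromorphic one-form
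\[
\vartheta_C=\frac{\alpha_1(t)}{t\,\alpha_3(t)}\,dt .
\]

\subsection{Generic two-forms}

\begin{definition}
The form $\sigma$ is \textbf{generic} if the following hold.
\begin{enumerate}
\item[(G1)] For every $C$, the polynomial $\alpha_3$ has $d_C$ distinct nonzero roots, and the residues of $\vartheta_C$ at these roots, at $0$ and at $\infty$ are not real.
\item[(G2)] For every $S$, the field $Z$ is not tangent to any irreducible curve $D\subset S$ with $D\not\subset\partial S$. (Vanishing along $D$ counts as tangency.)
\end{enumerate}
\end{definition}

Exchanging $w_1$ with $w_2$, or passing to the chart at the other end of $C$, replaces each residue $r$ by an element of $\pm r+\Z$. So (G1) does not depend on the chart. It implies that $C^\circ$ is a leaf of $\F$ and is a sphere with $d_C+2$ punctures.

It also describes the zeros of $Z|_S$ on $\partial S$. By \eqref{eq:Z} and \eqref{eq:div}, the linear part of $Z|_S$ at such a zero has two nonzero eigenvalues with ratio $r$ or $-1-r$, where $r$ is the residue there. This ratio is not real, so Poincar\'e's linearization theorem \cite{IY} applies and gives the following.

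\begin{fact}\label{fact:poincare}
Assume \textup{(G1)}. Each zero of $Z|_S$ on $C\subset\partial S$ is the centre of a coordinate bidisc in $S$ in which $C=\{y=0\}$ and $Z$ is a constant multiple of $r\,x\partial_x+y\partial_y$ with $r\notin\R$. The two axes are the only invariant curve germs at the origin, and every other leaf in the bidisc accumulates on $\{y=0,\ x\neq0\}$.
\end{fact}

\begin{proposition}\label{prop:generic}
Almost every element of $\mathcal V$ gives a generic form $\sigma$.
\end{proposition}

\begin{proof}
For fixed $\alpha_3$ with distinct nonzero roots and degree $d_C$, each residue of $\vartheta_C$ is a nonzero linear function of $\alpha_1$. So (G1) holds almost everywhere.

Fix $S$, with ray generator $n$, and put $H=K_Y|_S$ and $\mathfrak t=(N/\Z n)\otimes\C$. The restriction of the foliation to $S$ is given by an element of $H^0(S,H)\otimes\mathfrak t$. Since $\langle u,n\rangle=1$ on the facet of $S$, the resulting linear map $\mathcal V\to H^0(S,H)\otimes\mathfrak t$ is onto.

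Suppose (G1) holds and $Z$ is tangent to an irreducible curve $D\not\subset\partial S$. Every point of $D\cap C$ is a zero of $Z$. By Fact~\ref{fact:poincare}, it is not a torus-fixed point, and $D$ is smooth and transverse to $C$ there. Hence $D\cdot C\le d_C=H\cdot C$ for all $C\subset\partial S$. Thus $H-D$ is nef on the toric surface $S$, and so $h^0(H-D)\ge1$.

We count the linear conditions imposed by tangency to a given irreducible $D$ with this property. We use Hopf's inequality: nonzero finite-dimensional spaces $R,R'$ of sections of line bundles on an integral complex variety satisfy $\dim RR'\ge\dim R+\dim R'-1$. Let $R$ be the image of $H^0(S,H)$ in $H^0(D,H|_D)$. Then $\dim R\ge2$ because $H$ is very ample. Hopf's inequality on $S$ also gives
\[
\dim R=h^0(H)-h^0(H-D)\ge h^0(D)-1=\dim|D| .
\]
Let $R'\neq0$ be the image of $\mathfrak t$ in $H^0(D,\OO_D(D))$. Tangency to $D$ imposes exactly $\dim RR'$ conditions.

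If $\dim R'=2$, there are at least $\dim|D|+1$ conditions, which is more than the dimension of the linear system in which $D$ moves. If $\dim R'=1$, then $D$ is invariant under a one-parameter subgroup, so it is the closure of a coset of a one-dimensional subtorus. The cosets of a given subtorus form a one-parameter family, and each imposes at least two conditions. There are countably many linear systems and subtori. So the tuples satisfying (G1) but not (G2) lie in a countable union of proper subvarieties of $\mathcal V$.
\end{proof}

We fix a generic $\sigma$ from now on. By (G1) and (G2), it has finitely many zeros on $E$.

\section{Exact forms that are positive along the leaves}\label{sec:leaves}

For a real one-form $\eta$ on $Y^\circ$ or on $S^\circ$, let $f_\eta$ be the function for which the restriction of $d\eta$ to the leaves of $\F$ is $f_\eta$ times their area form. Let $\ell=\dist(\,\cdot\,,\Gamma)$. In this section we build three kinds of one-forms. The first two will control the distance of a closed current from $\Gamma$, and the third is the deformation that removes $\Gamma$.

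Positivity is moved along a leaf by the following device. It holds because a compactly supported two-form of integral zero on a disc has a compactly supported primitive.

\begin{fact}\label{fact:transport}
Let $\mathbb D\times\mathbb B$ be a flow box with plaques $\mathbb D\times\{y\}$. Let $p\ne p'$ be points of $\mathbb D$ and let $O\subset\mathbb D$ be a neighbourhood of $p$. There is a compactly supported one-form $\gamma$ on $\mathbb D$ such that $d\gamma$ is positive at $p'$ and nonnegative outside a compact subset of $O$. For every function $\phi$ on $\mathbb B$, the form $d(\phi\gamma)$ restricts to $\phi\,d\gamma$ on the plaques.
\end{fact}

\begin{proposition}\label{prop:surface}
For every $p\in S^\circ$ there is a compactly supported one-form $\eta$ on $S^\circ$ with $f_\eta\ge0$ and $f_\eta(p)>0$.
\end{proposition}

\begin{proof}
Let $G\subset S^\circ$ be the open set of points for which such a form exists. Suppose that $\eta$ works for $p$ and that $p'$ lies on the same plaque $\mathbb D\times\{0\}$. Apply Fact~\ref{fact:transport} with a bump function $\phi\ge0$ that is positive at $0$, taking $O\times\supp\phi$ inside $\{f_\eta>0\}$. Then $k\eta+\phi\gamma$ works for $p'$ when $k$ is large. So $G$ is a union of leaves.

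Each $C\subset\partial S$ contains $d_C\ge1$ zeros of $Z$ that are not torus-fixed. Take the bidisc of Fact~\ref{fact:poincare} at any one of them, small enough that it meets $\partial S$ only in $\{y=0\}$, and write $y=e^{s+i\theta}$. Where $y\neq0$, the functions $(s,\theta)$ are oriented local coordinates on the leaves, and $\partial_\theta|x|^2=-2\im(r)|x|^2$. Let $\beta\ge0$ be a bump function and let $g$ be a nonincreasing function that vanishes beyond a small positive number. The form $\eta=-\im(r)\,g(|x|^2)\beta(s)\,ds$ has compact support in $S^\circ$, and on the leaves
\[
d\eta=-2(\im r)^2\,g'(|x|^2)\,|x|^2\beta(s)\,ds\wedge d\theta\ \ge\ 0 .
\]
Varying $g$ and $\beta$, we see that $G$ contains the part $\{xy\neq0\}$ of the bidisc.

Let $F=S^\circ\setminus G$. The closure of $F$ in $S\cap Y^\circ$ is a union of leaves. It omits the points of $C^\circ$ in the bidisc just considered, so it is disjoint from $C^\circ$. By the last assertion of Fact~\ref{fact:poincare}, $F$ then also avoids a neighbourhood of each torus-fixed point. Hence, near $\partial S$, the set $F$ lies in the finitely many discs $\{x=0\}$.

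Let $F'$ be the set of points of $F$ near which $F$ is not a single plaque. This is a closed union of leaves in $S^\circ$, and it avoids a neighbourhood of $\partial S$. Its closure is therefore a compact subset of $S\setminus\partial S\cong(\C^*)^2$, obtained by adding some of the finitely many zeros of $Z$. Suppose $F'\neq\emptyset$, and choose a polynomial that vanishes at these zeros but not identically on $F'$. The set where its modulus is largest is a compact subset of $F'$, and by the maximum principle it is a union of leaves. On this set $|x_1|^2+|x_2|^2$ attains a maximum, where $x_1,x_2$ are the coordinates on $(\C^*)^2$. That is impossible, because this function is strictly subharmonic on leaves.

So $F'=\emptyset$, and $F$ is empty or a closed one-dimensional complex submanifold of the complement of a finite set in $S$. In the second case its closure is an algebraic curve, by the theorems of Remmert--Stein and Chow, which contradicts (G2). Hence $G=S^\circ$.
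\end{proof}

\begin{proposition}\label{prop:curve}
For every $p\in C^\circ$ there is a compactly supported one-form $\eta$ on $W^\circ$ such that
\begin{itemize}
\item $|d\eta|\lesssim\ell$,
\item $f_\eta\ge0$ on a neighbourhood of $\Gamma$, and
\item $\ell^2\lesssim f_\eta$ on a neighbourhood of $p$.
\end{itemize}
\end{proposition}

\begin{proof}
Use the chart \eqref{eq:Z} near its origin, and write $t=e^{s+i\theta}$. Along the leaves we have $\partial_\theta|w_i|^2=-2\im(a_i/a_3)|w_i|^2$. Let $r$ be the residue of $\vartheta_C$ at $0$. At the origin $a_1/a_3=r$ and $a_2/a_3=-1-r$. Take a bump function $\beta\ge0$ supported where $s\ll0$, and put
\[
\eta=\im(r)\,\big(|w_1|^2-|w_2|^2\big)\,\beta(s)\,ds ,
\]
cut off outside a small neighbourhood of $C$. Near $C$, on the leaves,
\[
d\eta=2\im(r)\Big(\im(a_1/a_3)|w_1|^2-\im(a_2/a_3)|w_2|^2\Big)\beta(s)\,ds\wedge d\theta .
\]
The coefficients of $|w_1|^2\beta$ and $|w_2|^2\beta$ are both close to $2(\im r)^2>0$. This proves the proposition for one point $p$ of $C^\circ$.

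To pass to another point of the same plaque, apply Fact~\ref{fact:transport} in a flow box in which $\Gamma=\{y=0\}$. Take $\phi\ge0$ of small support and equal to $|y|^2$ near $0$, and replace $\eta$ by $k\eta+\phi\gamma$ with $k$ large. Since $C^\circ$ is connected, we reach every point.
\end{proof}

For the third construction we use the coordinates $y_1=w_1$, $y_2=t\alpha_3(t)w_2$ and $t$ near $C^\circ$. By \eqref{eq:Z} and \eqref{eq:div},
\begin{align}
\sigma&=dy_1\wedge dy_2 &&\text{at points of }C^\circ,\label{eq:sigmaC}\\
dy_1&=y_1\vartheta_C+O(|y|^2),\quad dy_2=-y_2\vartheta_C+O(|y|^2) &&\text{on the leaves.}\label{eq:leaves}
\end{align}

\begin{lemma}\label{lem:twisted}
There are compactly supported complex one-forms $\psi_1,\psi_2$ on $C^\circ$ such that
\[
d\psi_1+\vartheta_C\wedge\psi_1=0,\qquad d\psi_2-\vartheta_C\wedge\psi_2=0,\qquad \int_{C}\psi_2\wedge\psi_1=1 .
\]
\end{lemma}

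\begin{proof}
The flat connections $d\pm\vartheta_C$ define dual rank one local systems $\mathcal L_\pm$ on $C^\circ$. By (G1) their monodromy around each puncture is nontrivial, so they have no cohomology on small punctured discs. Therefore $H^1_c(C^\circ,\mathcal L_+)\to H^1(C^\circ,\mathcal L_+)$ is an isomorphism. Since $H^0$ and $H^2$ vanish, this space has dimension $-\chi(C^\circ)=d_C>0$. The lemma now follows from Poincar\'e duality between $H^1_c(C^\circ,\mathcal L_-)$ and $H^1(C^\circ,\mathcal L_+)$.
\end{proof}

Pull back $\psi_1,\psi_2$ by $t$, and cut off the form $\re(y_1\psi_1+y_2\psi_2)$ outside a small neighbourhood of $C$. Let $\zeta$ be the sum of the resulting forms over all $C$. We may assume that the summands have disjoint compact supports in $W^\circ\cap\{\rho<\frac14\}$, each meeting $\Gamma$ only in its own curve. By \eqref{eq:leaves} and Lemma~\ref{lem:twisted}, the terms of $f_\zeta$ that are linear in $y$ cancel. Thus
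\begin{equation}\label{eq:zeta}
|f_\zeta|\lesssim\ell^2,\qquad\text{and}\qquad d\zeta=\re(dy_1\wedge\psi_1+dy_2\wedge\psi_2)\ \text{ at points of }C^\circ .
\end{equation}

\section{Construction of the Liouville form}\label{sec:construction}

We now make the two perturbations of $J_0$ and prove that the resulting almost complex structure is tamed by an exact form.

\subsection{Two perturbations of the complex structure}

Let $\Omega=\re\sigma$, and define an endomorphism $B$ of $TW$ by $\langle Bv,w\rangle=\Omega(v,w)$. It is skew and anticommutes with $J_0$. Over $W^\circ$ its kernel is $T\F$, and we write
\[
v=h+w,\qquad h\in T\F,\quad w\in T\F^\perp .
\]
Put $|v|_0^2=dd^c\rho(v,J_0v)=4|d\pi(v)|^2$ and
\[
q(v)=|v|_0^2+|Bv|^2 .
\]

\begin{lemma}\label{lem:q}
Let $v$ be a unit tangent vector at a point $p$.
\begin{enumerate}
\item For $p$ in a compact subset of $W^\circ$, we have $|w|^2\lesssim q(v)$.
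\item For $p$ in a compact subset of $W\setminus\Gamma$, we have $\dist(p,E)^2\lesssim q(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim holds because $B$ is invertible on $T\F^\perp$. The second is clear away from $E$, where $\pi$ is an immersion. Near $S\setminus\partial S$, take a toric chart with $S=\{w_1=0\}$ and put $z=w_1w_2t$. Then $(z,w_2,t)$ are coordinates there. Both coordinate curves of $S$ in this chart have $d_C\ge1$, so the exponents of $z$, $zw_2$ and $zt$ lie in $P$. These three monomials are therefore regular on $X$, and their differentials are bounded by a multiple of $|\cdot|_0$. Hence $|dz(v)|+|z|\,|dw_2(v)|+|z|\,|dt(v)|\lesssim|v|_0$, which gives $|z|\lesssim|v|_0$.
\end{proof}

\begin{lemma}\label{lem:J1}
There is an almost complex structure $J_1$ on $W$, tamed by the K\"ahler form, such that
\begin{enumerate}
\item $J_1=J_0$ on $\ker B$ and over $\{\rho\ge\frac14\}$, and $J_1$ preserves $T\F^\perp$,
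\item $\Omega(v,J_1v)\ge0$, and
\item $q(J_1v)\lesssim q(v)\lesssim(dd^c\rho+\Omega)(v,J_1v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=\epsilon\chi$, where $\epsilon>0$ is small and $0\le\chi\le1$ is supported in $\{\rho<\frac14\}$ and equals $1$ near $E$. Put
\[
Q=(1-e^2B^2)^{-1/2},\qquad J_1=(J_0+eB)Q .
\]
The operator $Q$ is symmetric and positive, and it commutes with $J_0$ and $B$. Since $(J_0+eB)^2=-Q^{-2}$, we have $J_1^2=-1$, and (1) holds. Also $|(J_1-J_0)v|\le c_1e|Bv|$ with $c_1$ independent of $\epsilon$. This gives the first inequality in (3), and shows that the K\"ahler form tames $J_1$ for small $\epsilon$.

Because $\Omega(v',J_0v')=0$ for every $v'$, in particular for $v'=Q^{1/2}v$, we have
\[
\Omega(v,J_1v)=e\,|Q^{1/2}Bv|^2\ge\tfrac12e|Bv|^2 .
\]
The Cauchy--Schwarz inequality for the semidefinite form $dd^c\rho(\cdot,J_0\cdot)$ gives
\[
dd^c\rho(v,J_1v)\ge\tfrac12|v|_0^2-c_2e^2|Bv|^2 ,
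\]
with $c_2$ independent of $\epsilon$. For small $\epsilon$ the sum is at least $\frac12|v|_0^2+\frac14e|Bv|^2$. This proves (3), since $|\cdot|_0$ is a norm on the closure of $\{\chi<1\}$.
\end{proof}

The curves $C$ are still $J_1$-holomorphic, so no exact form tames $J_1$. For the second perturbation, note that $\Omega$ is nondegenerate on $T\F^\perp$. So there is a unique endomorphism $A$ of $TW$, supported in $\supp\zeta$, such that
\begin{equation}\label{eq:A}
A(T\F^\perp)=0,\qquad A(T\F)\subset T\F^\perp,\qquad \Omega(Ah,w)=-d\zeta(h,w)
\end{equation}
for $h\in T\F$ and $w\in T\F^\perp$. For $\delta>0$ put
\[
\Phi_\delta=1+\delta A,\qquad J_\delta'=\Phi_\delta J_1\Phi_\delta^{-1},
\]
and define two-forms $\Theta_i$, supported in $\supp\zeta$, by
\begin{equation}\label{eq:expand}
(\Omega+\delta\,d\zeta)(\Phi_\delta\,\cdot\,,\Phi_\delta\,\cdot\,)=\Omega+\delta\,\Theta_1+\delta^2\Theta_2+\delta^3\Theta_3 .
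\end{equation}

\begin{lemma}\label{lem:gain}
\leavevmode
\begin{enumerate}
\item For unit vectors $v$, we have $|\Theta_1(v,J_1v)|\lesssim\ell^2+q(v)$.
\item There is an exact two-form $\Xi$ on $W$ such that $(\Theta_2+\Xi)(v,J_1v)>0$ whenever $v\neq0$ is tangent to some $C^\circ$ or is based at a zero of $\sigma$ in $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:A}, the form $\Theta_1$ pairs $T\F$ with $T\F^\perp$ to zero, and it agrees with $d\zeta$ on each of the two. So $\Theta_1(v,J_1v)=f_\zeta|h|^2+d\zeta(w,J_1w)$. Now (1) follows from \eqref{eq:zeta} and Lemma~\ref{lem:q}.

For $h,h'\in T\F$, equation \eqref{eq:A} gives
\[
\Theta_2(h,h')=\Omega(Ah,Ah')+d\zeta(Ah,h')+d\zeta(h,Ah')=-\Omega(Ah,Ah').
\]
Along $C^\circ$, equations \eqref{eq:sigmaC}, \eqref{eq:zeta} and \eqref{eq:A} give $dy_1(Ah)=\psi_2(h)$ and $dy_2(Ah)=-\psi_1(h)$. Hence $\Theta_2|_C=\re(\psi_2\wedge\psi_1)$, and this has integral $1$.

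Choose an exact form $\Xi_0$ that is K\"ahler near each of the finitely many zeros of $\sigma$ in $E$. The form $(\Theta_2+\Xi_0)|_C$ has integral $1$ and is positive near the punctures of $C^\circ$. So it agrees near the punctures with a positive area form on $C$ of integral $1$. The area form is then $(\Theta_2+\Xi_0)|_C+d\gamma_C$, with $\gamma_C$ compactly supported in $C^\circ$. Extend $\gamma_C$ to a form compactly supported in $W^\circ$ that vanishes near the other curves, and take $\Xi=\Xi_0+\sum_Cd\gamma_C$.
\end{proof}

\subsection{Estimates for closed currents}

Suppose that, for a sequence of values $\delta\to0$, there are probability measures $\mu_\delta$ on the unit tangent bundle of $W$ with
\begin{equation}\label{eq:closed}
\int\omega(\Phi_\delta v,\Phi_\delta J_1v)\,d\mu_\delta(v)=0\qquad\text{for every exact two-form $\omega$ on $W$.}
\end{equation}
These measures represent closed positive currents for $J_\delta'$. We identify functions on $W$ and subsets of $W$ with their pullbacks to the unit tangent bundle.

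\begin{lemma}\label{lem:estimates}
Under this assumption the following hold.
\begin{enumerate}
\item $\int q\,d\mu_\delta\lesssim\delta^2$.
\item $\big|\int f_\eta\,d\mu_\delta\big|\lesssim\delta\,\big(\int|d\eta|^2d\mu_\delta\big)^{1/2}$ for each one-form $\eta$ compactly supported in $W^\circ$.
\item $\mu_\delta(\K)\lesssim\delta^{3/2}$ for each compact set $\K\subset W^\circ\setminus\Gamma$.
\item $\int_\K\ell^2\,d\mu_\delta=o(\delta)$ for each compact set $\K\subset W^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The exact form $\omega=dd^c\rho+\Omega$ satisfies $|\omega(v,v')|\lesssim q(v)^{1/2}|v'|$. So by Lemma~\ref{lem:J1}(3) there are constants $c,c'>0$ such that, for unit vectors,
\[
\omega(\Phi_\delta v,\Phi_\delta J_1v)\ge c\,q(v)-c'\delta\,q(v)^{1/2}-c'\delta^2\ge\tfrac c2\,q(v)-O(\delta^2).
\]
Now integrate and use \eqref{eq:closed}.

(2) On $\supp\eta$ we have $|h|^2=1-|w|^2$ and $J_1h=J_0h$. By Lemma~\ref{lem:q}(1),
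\[
\big|d\eta(\Phi_\delta v,\Phi_\delta J_1v)-f_\eta\big|\lesssim|d\eta|\,(|w|+\delta)\lesssim|d\eta|\,\big(q(v)^{1/2}+\delta\big).
\]
Integrate, and apply \eqref{eq:closed}, the Cauchy--Schwarz inequality and (1).

(3) Let $a\in\{0,1\}$, and assume that $\mu_\delta(\K)\lesssim\delta^a$ for every compact $\K\subset W^\circ\setminus\Gamma$. This is trivial for $a=0$. We show that each $p\in W^\circ\setminus\Gamma$ has a neighbourhood of measure $O(\delta^{1+a/2})$. Applying this twice proves (3).

If $p\notin E$, the claim follows from (1) and Lemma~\ref{lem:q}(2). Otherwise $p\in S^\circ$ for some $S$. Extend the form of Proposition~\ref{prop:surface} to a form $\eta$ on $W$ whose support $\K'$ is compact in $W^\circ\setminus\Gamma$ and meets $E$ only in $S^\circ$. The Lipschitz function $f_\eta^-$ vanishes on $E$, so $f_\eta^-\lesssim q^{1/2}$ on $\K'$ by Lemma~\ref{lem:q}(2). Using (1) and (2) we get
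\[
\int f_\eta^+\,d\mu_\delta\le\Big|\int f_\eta\,d\mu_\delta\Big|+\int_{\K'}f_\eta^-\,d\mu_\delta\lesssim\delta\,\mu_\delta(\K')^{1/2}\lesssim\delta^{1+a/2}.
\]
Since $f_\eta(p)>0$, the claim follows.

(4) By (3), it suffices to bound the integral over a neighbourhood of each point $p\in C^\circ$. Take $\eta$ from Proposition~\ref{prop:curve}. The support of $f_\eta^-$ is compact in $W^\circ\setminus\Gamma$, so $\int f_\eta^-d\mu_\delta\lesssim\delta^{3/2}$. Moreover $|d\eta|\lesssim\ell$, and by (3) the measure of $\supp\eta\cap\{\ell\ge c\}$ tends to zero for each $c>0$. Thus $\int|d\eta|^2d\mu_\delta\to0$. By (2), we conclude that $\int f_\eta^+d\mu_\delta=o(\delta)$. Finally, $\ell^2\lesssim f_\eta^+$ near $p$.
\end{proof}

These estimates yield the existence half of our main result.

\begin{theorem}\label{thm:existence}
Let $Y\to X$ be a toric resolution of an isolated toric threefold singularity. If $K_Y\cdot C>0$ for every compact invariant curve $C$, then $Y$ is Liouville.
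\end{theorem}

\begin{proof}
We first show that for all sufficiently small $\delta$ no probability measure satisfies \eqref{eq:closed}. Otherwise there are such measures $\mu_\delta$ for a sequence $\delta\to0$, and we may assume that they converge weakly to a probability measure $\mu$.

By Lemma~\ref{lem:estimates}(1), $\mu$ is supported on $\{q=0\}$. This set lies over $E$, and over $W^\circ$ it consists of vectors tangent to $\F$. By Lemma~\ref{lem:estimates}(3), $\mu$ gives no mass to $W^\circ\setminus\Gamma$. So $\mu$ is carried by the vectors described in Lemma~\ref{lem:gain}(2), and therefore
\begin{equation}\label{eq:positive}
\int(\Theta_2+\Xi)(v,J_1v)\,d\mu>0 .
\end{equation}

On the other hand, apply \eqref{eq:closed} to the exact form $\Omega+\delta\,d\zeta+\delta^2\,\Xi$. By \eqref{eq:expand},
\[
0=\int\Omega(v,J_1v)\,d\mu_\delta+\delta\int\Theta_1(v,J_1v)\,d\mu_\delta+\delta^2\int(\Theta_2+\Xi)(v,J_1v)\,d\mu_\delta+O(\delta^3).
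\]
The first term is nonnegative by Lemma~\ref{lem:J1}(2). The form $\Theta_1$ is compactly supported in $W^\circ$, so the second term is $o(\delta^2)$ by Lemma~\ref{lem:gain}(1) and Lemma~\ref{lem:estimates}(1) and (4). Dividing by $\delta^2$ and letting $\delta\to0$ contradicts \eqref{eq:positive}.

Fix $\delta$ so small that there is no such measure and that the K\"ahler form tames $J_\delta'$. Since $J_\delta'=J_0$ over $\{\rho\ge\frac14\}$, Proposition~\ref{prop:duality} gives a one-form $\lambda$, equal to $d^c\rho$ near $\partial W$, such that $d\lambda$ tames $J_\delta'$. Every form on the segment from the K\"ahler form to $d\lambda$ tames $J_\delta'$. This segment is the path required in Definition~\ref{def:liouville}.
\end{proof}

\section{The classification of Liouville resolutions and fillings of lens spaces}\label{sec:classification}

We now drop the assumption that all $d_C$ are positive, and show that it was necessary.

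\begin{proposition}\label{prop:obstruction}
If a projective toric resolution $Y$ is Liouville, then $d_C>0$ for all $C$.
\end{proposition}

\begin{proof}
Along the path of Definition~\ref{def:liouville}, choose tamed almost complex structures that equal $J_0$ on a fixed collar of $\partial W$. By the maximum principle, no nonconstant holomorphic sphere meets this collar. Symplectic six-manifolds are semipositive, so the genus zero Gromov--Witten invariants of $W$ are defined and are constant along the path \cite[Chapter 7]{MS}. They vanish in every nonzero class, because the last form is exact.

Suppose that some $d_C\le0$. The curves $C$ generate the cone of compact curves, so this cone has an extremal ray on which $K_Y\le0$. We choose the ray to have $K_Y<0$ if possible. In particular, if $K_Y$ vanishes on the chosen ray, then $K_Y$ is nef.

We use the description of extremal rays of smooth projective toric varieties in \cite{Re,Ca}. (It applies after compactifying $X$ to a projective toric variety that is smooth away from $o$.) The curves in the ray sweep out an invariant subvariety $V$, which is a $\PP^{k}$-bundle with $k\ge1$, and they are exactly the curves in its fibres. The normal bundle $\mathcal N$ of $V$ restricts to a fibre as $\bigoplus_j\OO(-c_j)$, with all $c_j\ge1$. In our case $V\subset E$. Let $F$ be a line in a fibre, and put
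\[
m_F=-K_Y\cdot F=k+1-\sum_j c_j\ge0 .
\]

The stable maps of class $[F]$ are the lines in the fibres. They form a compact complex manifold $\mathcal M$, cut out cleanly, with obstruction bundle $H^1(F,\mathcal N)$. Its Euler class computes the invariants of class $[F]$ \cite[Section 7.2]{MS}. Consider the invariant with $m_F$ insertions of $\kappa^2$, where $\kappa$ is the K\"ahler class. There are three cases.
\begin{itemize}
\item $V=F$ and $\mathcal N=\OO(-1)^{\oplus2}$. The invariant is $1$.
\item $V$ is a ruled surface $p\colon V\to\PP^1$, and $c_1\in\{1,2\}$. If $c_1=1$, the invariant is $\int_V\kappa^2>0$. If $c_1=2$, then $K_Y|_V=p^*\OO(j)$, and $j\ge0$ because $K_Y$ is nef. The obstruction bundle is $R^1p_*(K_V\otimes K_Y^{-1})=\OO(-2-j)$, so the invariant is $-2-j\ne0$.
\item $V=\PP^2$ and $c_1\in\{1,2,3\}$. Then $\mathcal M$ is the dual plane. Let $\mathcal U$ be its tautological bundle of rank two. The obstruction bundle is $\Sym^{c_1-2}\mathcal U\otimes\det\mathcal U$, which we read as zero for $c_1=1$. The invariant is a positive multiple of $1$, $-1$ or $3$, respectively.
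\end{itemize}
In each case the invariant is nonzero, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be an isolated toric threefold singularity with cone $\tau$, and let $Y\to X$ be a projective toric resolution. The following are equivalent.
\begin{enumerate}
\item $Y$ is Liouville.
\item $K_Y\cdot C>0$ for every compact invariant curve $C$.
\item The fan of $Y$ is the fan over the bounded faces of $\Delta_\tau$.
\end{enumerate}
In particular, $X$ has at most one Liouville toric resolution. It has one if and only if \eqref{eq:criterion} holds, and then the link of $X$ is Liouville fillable.
\end{theorem}

\begin{proof}
The equivalences are Theorem~\ref{thm:existence}, Proposition~\ref{prop:obstruction} and Fact~\ref{fact:klein}. The fan in (3) is projective, and it does not subdivide the regular proper faces of $\tau$. It is smooth exactly when \eqref{eq:criterion} holds.
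\end{proof}

We finish by working out the families listed in the introduction. The singularity of type $\frac1r(c_1,c_2,c_3)$ has $\tau=\langle e_1,e_2,e_3\rangle$ and $N=\Z^3+\Z\cdot\frac1r(c_1,c_2,c_3)$.

\begin{corollary}
Let $r>a\ge1$ be coprime, and let $r/a=b_1-1/(b_2-\cdots-1/b_s)$ be the Hirzebruch--Jung continued fraction. If $b_i\ge3$ for all $i$ and $b_s\ge4$, then the standard contact lens space of type $\frac1r(1,1,a)$ has a Liouville filling whose fourth Betti number is $s$.
\end{corollary}

\begin{proof}
In the plane spanned by $n_0=e_3$ and $n_{s+1}=e_1+e_2$, the Hirzebruch--Jung algorithm gives lattice vectors $n_1=\frac1r(1,1,a),n_2,\dots,n_s$ with $n_{i-1}+n_{i+1}=b_in_i$. Consecutive vectors form a basis of the lattice in that plane. The cone $\langle e_1,e_2,n_s\rangle$ and the cones $\langle e_j,n_i,n_{i+1}\rangle$, for $j=1,2$ and $0\le i<s$, define a toric resolution with $s$ compact surfaces.

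We apply \eqref{eq:wall}. The wall $\langle e_j,n_i\rangle$ has $d_C=b_i-2$ for $1\le i<s$, and $d_C=b_s-3$ for $i=s$. For the wall $\langle n_i,n_{i+1}\rangle$, write $e_1+e_2=p_in_{i+1}-p_{i+1}n_i$. Here $p_s=1$, $p_{s-1}=b_s$ and $p_{i-1}=b_ip_i-p_{i+1}$. The differences $p_i-p_{i+1}$ increase as $i$ decreases, so $d_C=p_i-p_{i+1}-2\ge b_s-3$. Thus all $d_C$ are positive, and Theorem~\ref{thm:main} applies. The filling $W$ retracts onto $E$, which gives the Betti number.
\end{proof}

\begin{example}
Let $p\ge3$, and consider the type $\frac1{p^3-1}(1,p,p^2)$. With indices modulo $3$, the vectors $n_i=(e_i+pe_{i+1}+p^2e_{i+2})/(p^3-1)$ form a basis of $N$, and $e_i=pn_{i+1}-n_i$. The seven regular cones
\[
\langle n_1,n_2,n_3\rangle,\qquad\langle e_i,n_{i+1},n_{i+2}\rangle,\qquad\langle e_i,e_{i+1},n_{i+2}\rangle
\]
subdivide $\tau$. The wall relations are $e_i+n_i=pn_{i+1}$ and $e_{i+2}+n_{i+2}=p^2n_{i+1}-pe_i$. So every $d_C$ equals $p-2$ or $p^2-p-2$, and the lens space is Liouville fillable. The smallest case is $\frac1{26}(1,3,9)$.
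\end{example}

\begin{example}
Let $\mathcal L$ be an ample line bundle on a smooth projective toric surface $S$, with $(S,\mathcal L)\neq(\PP^2,\OO(1))$. Let $Y$ be the total space of $\mathcal L^{-1}$. Then $K_Y|_S=K_S\otimes\mathcal L$. So the disc bundle deforms to a Liouville domain if and only if $K_S\otimes\mathcal L$ is ample.
\end{example}

\begin{remark}\label{rem:weinstein}
If $E$ contains a surface, then $H_4(W)\neq0$, so the Liouville domain $W$ is not Weinstein. In fact a lens space $S^5/G$ with $G\neq1$ has no Weinstein filling at all. Such a filling would have fundamental group $G$, so the fundamental class of $S^5/G$ would vanish in $H_5(BG;\Z)\cong G$. But this class is a generator.
\end{remark}

\appendix
\section{Exact taming forms on a domain with convex boundary}

We record the version of Sullivan's duality \cite{Su} that was used in Theorem~\ref{thm:existence}, together with the adjustment at the boundary. The torus action plays no role here.

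\begin{proposition}\label{prop:duality}
Let $J$ be an almost complex structure on $W$ that equals $J_0$ over $\{\rho\ge\frac14\}$, and let $\Phi$ be an automorphism of $TW$. Then one of the following holds.
\begin{enumerate}
\item There is a one-form $\lambda$, equal to $d^c\rho$ near $\partial W$, such that $d\lambda$ tames $J$.
\item There is a probability measure $\mu$ on the unit tangent bundle of $W$ such that
\[
\int d\eta(\Phi v,J\Phi v)\,d\mu=0
\]
for every one-form $\eta$ on $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functions $v\mapsto d\eta(\Phi v,J\Phi v)$ form a linear subspace of the continuous functions on the unit tangent bundle, which is compact. Suppose this subspace misses the open convex cone of strictly positive functions. By the Hahn--Banach and Riesz theorems, it is then annihilated by a nonzero positive measure, and (2) holds.

Otherwise some $d\eta$ tames $J$. Choose a smooth convex function $g$ on $[0,1]$ with $g=0$ on $[0,\frac14]$ and $g'=1$ on $[\frac12,1]$. Choose a function $\chi$ on $W$ that equals $1$ on $\{\rho\le\frac12\}$ and $0$ near $\partial W$. Put
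\[
\lambda=d^c(g\circ\rho)+\epsilon\chi\eta .
\]
The form $dd^c(g\circ\rho)$ is supported where $J=J_0$, and it is nonnegative on complex lines. So $d\lambda$ tames $J$ over $\{\rho\le\frac12\}$ for every $\epsilon>0$. Over $\{\rho\ge\frac12\}$ the form $dd^c(g\circ\rho)=dd^c\rho$ is K\"ahler, so $d\lambda$ tames $J$ there when $\epsilon$ is small. Thus (1) holds.
\end{proof}

\end{document}
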